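\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\ee}{\mathfrak e}
\newcommand{\bb}{\mathsf b}
\newcommand{\yy}{\mathsf y}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SpG}{SpG}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{The spectral edge of Weil--Petersson\\random surfaces with growing cusp number}
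\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the rate at which the spectral gap of a Weil--Petersson
random hyperbolic surface of genus $g$ with $n=o(\sqrt g)$ cusps
approaches $1/4$. The deficit is at most of order $(n/g)^{2/3}+n^2/g$,
and we find its limit law when $n\to\infty$. It is asymptotic to
$(27n/(32\pi^2g))^{2/3}$ for $n\ll g^{1/4}$ and has a Fr\'echet law at
scale $n^2/g$ for $n\gg g^{1/4}$. We also count eigenvalues up to the
threshold itself: if $n\to\infty$, then with high probability there are
$(1/3+o(1))n$ of them below $1/4$. The proof uses integration by parts
on moduli space to obtain a local law for closed surfaces, and then
treats the cusps as resonant point scatterers at independent positions.
\end{abstract}

\section{Introduction}

The spectral gap of a finite-area hyperbolic surface with cusps cannot
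exceed $1/4$, the bottom of the continuous spectrum. Huang
\cite[Theorem~1.1]{Huang} proved that a Weil--Petersson random surface of
genus $g$ with $n=o(\sqrt g)$ cusps attains this value asymptotically:
for fixed $\varepsilon>0$, the expected number of eigenvalues in
$(0,1/4-\varepsilon]$ is at most $C_\varepsilon(n+1)^2/g$. Here we let
$\varepsilon$ tend to zero. We obtain the exact rate of convergence
throughout the range $1\ll n\ll\sqrt g$, with a change of behaviour at
$n\asymp g^{1/4}$.

Let $\PP_{g,n}$ be the Weil--Petersson probability measure on the moduli
space $\mathcal M_{g,n}$, and let $X$ have law $\PP_{g,n}$. For
$\varepsilon>0$, let $N_\varepsilon(X)$ be the number of $L^2$
eigenvalues in $(0,1/4-\varepsilon]$, and let $N_0(X)$ be the number in
$(0,1/4)$. Multiplicities and residual eigenvalues are included. Write
$\SpG(X)$ for the bottom of the nonzero spectrum, and put
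\[
 \Def(X)=\frac14-\SpG(X),\qquad
 x_*=\Bigl(\frac{27}{32\pi^2}\Bigr)^{2/3}=0.194\ldots
\]

\begin{theorem}[Exact rate for the spectral gap]\label{thm:gap}
Let $g\to\infty$ and $1\le n=o(\sqrt g)$. The random variables
$\Def(X)/\bigl((n/g)^{2/3}+n^2/g\bigr)$ are tight. Moreover:
\begin{enumerate}
\item[(a)] If $n\to\infty$ and $n=o(g^{1/4})$, then
$(g/n)^{2/3}\Def(X)\to x_*$ in probability.
\item[(b)] If $n/g^{1/4}\to c\in(0,\infty)$, then
$\PP_{g,n}\{\Def(X)\le x(n/g)^{2/3}\}$ tends to zero for $x<x_*$, and to
$\exp\bigl(-c^{4/3}/(2\pi^2u^2x)\bigr)$ for $x>x_*$. Here $u\in(4/3,2)$
solves $u^2(2-u)=\pi^{-2}x^{-3/2}$.
\item[(c)] If $n/g^{1/4}\to\infty$, then
$\PP_{g,n}\{\Def(X)\le xn^2/g\}\to\exp\bigl(-1/(8\pi^2x)\bigr)$ for $x>0$.
\end{enumerate}
\end{theorem}

In case (c) the lowest nonzero eigenvalue is created by the two closest
cusps. In case (a) it is created by all the cusps together, and it is the
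edge of a band of about $n/3$ eigenvalues (Theorem~\ref{thm:count}). For
bounded $n$ we prove only tightness. Our statements concern convergence
in law or in probability, and not expectations.

\subsection{Relation to previous results}

For closed surfaces, the gap $3/16-\varepsilon$ is due to Wu and Xue
\cite{WX} and to Lipnowski and Wright \cite{LW}. Anantharaman and Monk
\cite{AM} reached $1/4-\varepsilon$, and Hide, Macera and Thomas
\cite{HMT} obtained a polynomial rate. He, Sun and Wu \cite{HSW} recently
computed the mean eigenvalue count at the scale $g^{-2/3}$ with the trace
formula. The eigenvalue bound in Theorem~\ref{thm:local} below is thus
not new. We also need the Green function at individual points, and our
argument is independent of theirs.

With cusps, uniform gaps were found by Hide \cite{Hide}, Shen and Wu
\cite{SW}, and He, Wu and Xue \cite{HWX}. Convergence to $1/4$ for
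$n=o(\sqrt g)$ was proved in \cite{Huang} and, independently, by He,
Hide, Macera, Thomas, Wu and Zhang \cite{HHMTWZ}. The latter show that
$\Def(X)\le((1+n^2)/g)^c$ with high probability, for some unspecified
$c>0$. By Theorem~\ref{thm:gap}, every $c<2/3$ is admissible there and no
$c>2/3$ is. At the scale $n\asymp\sqrt g$, Wang et al.\ \cite{Wang}
proved that the spectrum in $(0,1/4)$ converges to a Poisson process
generated by pairs of pants with two cusps. Case (c) shows that this
mechanism governs the gap down to $n\asymp g^{1/4}$.

Several of our tools come from random matrix theory. The use of a
self-consistent equation, the Ward identity and continuity in the
spectral parameter follows the local laws for random regular graphs
\cite{BHY,HMY}. A Schiffer-type variation of the metric takes the place
of their edge switchings. Lemma~\ref{lem:sample} combines the barrier
method of \cite{BSS,CT} with the random characteristics of \cite{vSW}.
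Its limiting equation is of Marchenko--Pastur type \cite{MP}, and case
(b) is analogous to the transition of \cite{BBP}.

\subsection{The count in shrinking windows}

Set $F(\beta)=0$ for $0\le\beta\le32/27$. For $32/27<\beta\le\infty$,
define $F$ by
\begin{equation}\label{eq:F}
 \beta=\frac{32\cos^2\alpha}{(4\cos^2\alpha-1)^3},\qquad
 F(\beta)=\frac1\pi\Bigl(\alpha-\frac13\cos\alpha\,\sin3\alpha\Bigr),
 \qquad 0<\alpha\le\frac\pi3 .
\end{equation}
This function is continuous, it is positive for $\beta>32/27$, and
$F(\infty)=1/3$.

\begin{theorem}[Eigenvalue count at the edge]\label{thm:count}
Let $n\to\infty$ with $n=o(\sqrt g)$. Then
\[
 N_0(X)/n\longrightarrow1/3\quad\text{in probability}.
\]
Suppose also that $\varepsilon\to0$ and
$n/(\pi^2g\varepsilon^{3/2})\to\beta\in[0,\infty]$.
\begin{enumerate}
\item[(i)] We have $N_\varepsilon(X)/n\to F(\beta)$ in probability.
\item[(ii)] Let $\beta<32/27$, and let $u\in(4/3,2]$ solve
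$u^2(2-u)=\beta$. If $n^2/(2\pi^2u^2g\varepsilon)$ has a finite limit,
then $N_\varepsilon(X)$ converges in law to a Poisson variable with that
mean.
\end{enumerate}
\end{theorem}

We expect the constant $1/3$ to persist for all $n=o(g)$. Our proof does
not reach that range.

\subsection{Proof structure and conventions}

There are three steps. First, we estimate the Green function of a closed
random surface down to distance $g^{-2/3}$ from the edge
(Sections~\ref{sec:regular}--\ref{sec:local}). Second, we show that $X$
is close in total variation to a closed random surface punctured at $n$
independent uniform points (Section~\ref{sec:coupling}). Third, we reduce
the eigenvalue count to the matrix of Green function values at those
points, and we find the spectrum of that matrix
(Sections~\ref{sec:reduction} and~\ref{sec:matrix}).

The Laplacian is nonnegative, and the spectral parameter is
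$z=s(1-s)=1/4-\eta^2$ with $s=1/2+\eta$. Let $G_0(d)=G_0^{(s)}(d)$ be the
kernel of $(\Delta-z)^{-1}$ on $\HH$, continued analytically in $s$. Let
$\phi=\phi_s$ be the radial eigenfunction with $\phi(0)=1$. A point as a
subscript fixes one argument of a kernel, as in
$G_{0,x}=G_0(d(x,\cdot))$. We use the standard formulas
\begin{equation}\label{eq:G0}
\begin{gathered}
 G_0(d)=\frac{\Gamma(s)\,e^{-sd}}{2\sqrt\pi\,\Gamma(s+\frac12)}
   \bigl(1+O(e^{-2d})\bigr),\qquad
 \partial_sG_0(0)\big|_{s=1/2}=-\frac\pi4,\\
 2\pi\sinh d\,(G_0\phi'-G_0'\phi)=1,\qquad
 G_0^{(s)}-G_0^{(1-s)}=\tfrac12\cot(\pi s)\,\phi_s .
\end{gathered}
\end{equation}
Comparing distance with a Busemann function gives, for $\alpha\ge0$,
\begin{equation}\label{eq:circle}
 \text{mean of }e^{-\alpha d(\cdot,y)}\text{ over }\partial B(x,\rho)
 \ \le\ e^{-\alpha d(x,y)}\phi_\alpha(\rho).
\end{equation}
The left side is symmetric in $\rho$ and $d(x,y)$, and
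$\phi_\alpha(\rho)\le C(1+\rho)e^{(\alpha-1)\rho}$ for $\alpha\ge1/2$.
Hence convolution with a locally integrable radial function that decays
like $\rho^Ce^{-\alpha'\rho}$ preserves the bound $Ce^{-\alpha d}$ when
$1/2\le\alpha<\alpha'$.

For $n=o(\sqrt g)$, the volumes of moduli spaces satisfy
\cite[Theorems~1.2 and~1.8]{MZ}
\begin{equation}\label{eq:MZ}
 V_{g,n}=\bigl(C_{\rm MZ}+o(1)\bigr)g^{-1/2}(4\pi^2)^{2g-3+n}(2g-3+n)!\,.
\end{equation}
The genus is always large. The symbol $\LL$ denotes $C(\log g)^C$, where
$C$ may change from line to line. The symbols $o_P$ and $O_P$ refer to
convergence and boundedness in probability.

\section{Regular surfaces and a cutoff on moduli space}\label{sec:regular}

We collect the geometric properties needed later and impose them through
a cutoff with a small gradient. Let $Y=\Gamma\backslash\HH$ be closed of
genus $g$ and area $A=4\pi(g-1)$. Write $\av$ for the average over $Y$,
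and put
\[
 R=0.9\log g,\qquad t=10^{-3}\log g,\qquad
 \ee(x)=\max\{e^{-\inj(x)},e^{-R/2}\}.
\]
Call $Y$ \emph{regular}, with constant $C_0$, if the following hold for
all $x,y\in\HH$ and $\rho\ge0$.
\begin{enumerate}
\item[(R1)] The systole is at least $1/C_0$, and $\lambda_1(Y)\ge1/10$.
\item[(R2)] The $\gamma\in\Gamma$ with $d(x,\gamma x)\le0.2\log g$ lie in
one cyclic subgroup.
\item[(R3)] $\#\{\gamma:d(x,\gamma y)\le\rho\}\le
C_0(1+\min\{\rho,R\})^{20}(1+e^{\rho-R})$.
\item[(R4)] $\av\ee^2\le2g^{-0.9}$.
\end{enumerate}
Later constants may depend on $C_0$. By (R1),
$\sum_{\gamma\ne1}e^{-2d(x,\gamma x)}\le C\ee(x)^2$.

We identify tangent vectors to $\mathcal M_g$ with trace-free,
divergence-free symmetric $2$-tensors (TT tensors). Their $L^2$ product
is a constant multiple of the Weil--Petersson metric, and gradients on
$\mathcal M_g$ are taken for this product.

\begin{lemma}[Cutoff]\label{lem:cutoff}
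For each $\delta_0>0$ there are $C_0$ and Lipschitz functions
$\omega:\mathcal M_g\to[0,1]$, supported on regular surfaces, such that
$\PP(\omega=1)\ge1-\delta_0$ and, almost everywhere,
\[
 \|\nabla\omega\|_{L^1(Y)}\le\LL\omega+g^{-c\log g}.
\]
\end{lemma}

\begin{proof}
\emph{Subsurfaces.} This step extends the tangle-free estimate of Monk
and Thomas \cite{MT}. By \cite[Theorem~4.2]{Mir13} and \cite{WX,LW},
outside probability $\delta_0/2$ the systole is bounded below and
$\lambda_1\ge1/6$. Buser's inequality then bounds the Cheeger constant
below.

Consider connected subsurfaces with geodesic boundary and connected
complement, with Euler characteristic $-j$, $1\le j\le\log^2g$, and with
boundary length at most $\ell=1.9j\log g$. The volume polynomial of such
a subsurface has nonnegative coefficients and degree at most $3j$. By
\cite[Lemma~3.2]{Mir13} and \eqref{eq:MZ}, it is at most $(C\ell)^{Cj}$,
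and that of the complement is at most $e^{\ell/2}(C/g)^jV_{g,0}$.
Mirzakhani's integration formula \cite{Mir07} bounds the expected number
of these subsurfaces by $\sum_j(\log g)^{Cj}g^{-j/20}=o(1)$. Assume that
there are none.

Let $T\subset Y$ be a connected graph of geodesic arcs, of length
$|T|\le100\log g$. Let $S(T)$ be a thin neighbourhood of $T$ with the
complementary discs added. The area of a disc is at most its perimeter,
and the signed area between a simple closed curve and its geodesic is at
most the length of the curve. Hence $|\chi(S(T))|\le C\log g$. Now add
all complementary components except the largest. By the Cheeger bound we
still have $|\chi|\le C\log g$, and neither $\chi$ nor the boundary
length has increased. Tightening the boundary gives
\begin{equation}\label{eq:chi}
 -\chi(S(T))\le|T|/(0.95\log g).
\end{equation}

\emph{Short loops.} By \eqref{eq:chi}, any two loops at $x$ of length at
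most $0.21\log g$ commute. Also, primitive closed geodesics shorter than
$0.94\log g$ are simple, and by the preceding step they are
nonseparating. The integration formula gives
$\E\sum\ell e^{-\ell}\le\LL$ for the sum over simple nonseparating
geodesics in this range. Unfolding shows that $e^{-2\inj}$ has integral
at most $C\sum\ell e^{-\ell}$ over $\{2\inj\le0.94\log g\}$. We may thus
assume $\av e^{-2\inj}\le g^{-0.93}$.

\emph{Lattice points.} Fix $x,y\in Y$ and consider the geodesic arcs from
$x$ to $y$ of length at most $0.91\log g$. Start with one of them, and
add an arc whenever this lowers $\chi(S(T))$. After $j$ arcs we have
$\chi\le2-j$, so by \eqref{eq:chi} the process stops with $j<48$. A
further arc then changes $S(T)$ only by annuli. Hence every arc is
homotopic, with fixed endpoints, into the union $S'$ of $S(T)$ and its
complementary annuli.

If $S'$ is a disc, there is only one arc. Otherwise, since quadrilaterals
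in $\HH$ are thin, all the arcs stay within bounded distance of the
geodesic representative of $S'$ and two segments of length $O(\log g)$.
This region is covered by $C\log g$ unit balls. Cut each arc into ten
equal pieces. Given the balls containing its endpoints, a piece has at
most $C\log g$ homotopy classes, because short loops commute. So there
are at most $C\log^{20}g$ arcs.

\emph{The cutoff.} Let $\mathcal G^0$ be the set of surfaces with these
properties. Let $\operatorname{dist}$ be the Finsler distance on
$\mathcal M_g$ given by the supremum norm of TT tensors. For a small
absolute $c'$, surfaces at distance at most $c'$ are $1.001$-bi-Lipschitz
equivalent. Thus the $c'$-neighbourhood of $\mathcal G^0$ consists of
regular surfaces. Here (R3) follows from (R1) and (R2) when
$\rho\le0.1\log g$. When $\rho>R$, it follows by covering $B(x,\rho)$
with $Ce^{\rho-R}$ balls of radius $R+C$. Set
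\[
 \omega=\bigl(1-\operatorname{dist}(\cdot,\mathcal G^0)/c'\bigr)_+^{\lceil\log^2g\rceil}.
\]
The projection onto TT tensors is uniformly bounded on $L^\infty$, by
\eqref{eq:Bergman} below. So the norm dual to the supremum norm is
comparable to the $L^1$ norm. The gradient bound follows by treating
$\operatorname{dist}\le c'/2$ and $\operatorname{dist}>c'/2$ separately.
\end{proof}

\begin{lemma}[Short loops are sparse]\label{lem:sparse}
If $Y$ is regular and $x\in\HH$, then
\[
 \int_{B(x,3t)}\ee\le\LL,\qquad
 \int_{B(x,t+1)}\sum_{\gamma\ne1}e^{-2d(\gamma w,[x,w])}\,dw\le\LL .
\]
\end{lemma}

\begin{proof}
The floor $e^{-R/2}$ and the elements with $d(x,\gamma x)>0.2\log g$
contribute $o(1)$. The other elements number $O(\log g)$. If there are
any, they share one axis, at distance $O(\log g)$ from $x$. Let $w_0$ be
the projection of $w$ to this axis, and let $\varrho=d(w,w_0)$. These
elements move $w$ by at least $2\varrho-C$, and the area element is
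$\cosh\varrho\,d\varrho\,dw_0$. This gives the first bound.

The segment $[x,w]$ lies within bounded distance of
$[x,x_0]\cup[x_0,w_0]\cup[w_0,w]$. The last two pieces are at distance at
least $\varrho-C$ from $\gamma w$. Each summand is therefore at most
$Ce^{-2\varrho}+Ce^{-2d(\gamma w,[x,x_0])}$, which has integral
$O(\log g)$.
\end{proof}

\section{Integration by parts on moduli space}\label{sec:ibp}

We compute the divergence of a deformation concentrated near one point,
and then its effect on the Green function $G=(\Delta_Y-z)^{-1}$.

Let $(h_i)$ be an orthonormal basis of TT tensors. The derivative
$\partial_i$ varies the metric by $h_i$ and keeps the points of the
smooth surface fixed. It does not change the area form, and
\[
 \partial_id(x,y)=\frac12\int_{[x,y]}h_i,\qquad
 \partial_iG(x,y)=\int_Yh_i(\nabla G_x,\nabla G_y).
\]
For a unit vector $v$ at $w$, put $\partial_v=\sum_ih_i(v,v)\partial_i$.
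The reproducing formula for holomorphic quadratic differentials reads
\begin{equation}\label{eq:Bergman}
 h_v:=\sum_ih_i(v,v)h_i=\sum_{\gamma\in\Gamma}h^0_{\gamma v},\qquad
 h_v^0=4b_0\Re(d\zeta^2),\qquad |h^0_v|\le Ce^{-2d(w,\cdot)} .
\end{equation}
Here $b_0>0$ is absolute, and $\zeta$ is the disc coordinate centred at
$w$ in which $v$ is real. Define
\[
 B_v(U,U')=\int_\HH h^0_v(\nabla U,\nabla U'),\qquad
 \bb(d)=\frac{b_0}2\int_0^d\cosh^{-4}(\rho/2)\,d\rho .
\]
Unfolding gives $\partial_vG(x,y)=B_v(G_x,G_y)$. Whenever a pair $(x,w)$
is in use, we write $d=d(x,w)$ and $v=\nabla_wd$.

\subsection{The divergence formula}

\begin{lemma}\label{lem:ibp}
Let $\kappa\in C_c^\infty(0,\infty)$. Let $\Phi(Y,x,w)$ be a locally
Lipschitz function of a surface and a pair
$(x,w)\in\Gamma\backslash(\HH\times\HH)$, supported on regular surfaces.
Then
\begin{equation}\label{eq:ibp}
 \E\av_x\int_\HH\Bigl\{\kappa(d)\,\partial_v\Phi+
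 \Bigl(\frac{(\bb\kappa\sinh d)'}{\sinh d}+E_\kappa\Bigr)\Phi\Bigr\}dw=0,
\end{equation}
where
\[
 |E_\kappa|\le C(|\kappa|+|\kappa'|)\Bigl[(1+d)\sum_{\gamma\ne1}
 e^{-2d(\gamma w,[x,w])}+\int_\HH e^{-2d(w,w')}\ee(w')^2\,dw'\Bigr].
\]
\end{lemma}

\begin{proof}
Let $\mathsf g$ be the metric of $Y$. As local coordinates take the
hyperbolic metrics $\mathsf g_\tau$ conformal to
$\mathsf g+\sum\tau_ih_i$. The conformal factor is $1+O(|\tau|^2)$. Let
$h_i(\tau)$ be the TT part of $\partial_i\mathsf g_\tau$. The derivative
of a projection maps its range into its kernel, so $\partial_jh_i(0)$ is
orthogonal to the TT tensors. Also $\operatorname{tr}(h_ih_jh_k)=0$ in
dimension two. Hence
$\langle h_i(\tau),h_j(\tau)\rangle=\delta_{ij}+O(|\tau|^2)$, as in
Ahlfors \cite{Ahl}.

Let $Q$ be a trace-free tensor field that depends naturally on the
metric. Its TT part is a vector field on $\mathcal M_g$. Since $h_i^2$ is
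a multiple of the identity, the divergence of this field is
\begin{equation}\label{eq:div}
 \sum_i\partial_i\langle Q,h_i(\tau)\rangle
 =\sum_i\langle\partial_iQ,h_i\rangle+\langle Q,H\rangle,
\end{equation}
where $H$ is the trace-free part of $\sum_i\partial_ih_i(0)$. We
linearize the TT equations and use that $\nabla h_i$ is totally
symmetric. This gives $\operatorname{tr}\partial_ih_i=|h_i|^2$ and
$\Div\partial_ih_i=\frac34\,d|h_i|^2$. Thus $\Div H=\frac14\,d\mathsf B$
with $\mathsf B=\sum|h_i|^2$. The trace-free Hessian satisfies
$\Div\Hess_0f=-\frac12\,d(\Delta+2)f$, so
\[
 H=-\tfrac12\Hess_0(\Delta+2)^{-1}\mathsf B .
\]
By \eqref{eq:Bergman}, $\mathsf B$ is a constant plus a function that is
$O(\ee^2)$ together with its derivatives. The kernel of $(\Delta+2)^{-1}$
on $\HH$ decays like $e^{-2d}$. Hence
$|H(w)|\le C\int e^{-2d(w,w')}\ee(w')^2dw'$.

Now take
$Q(w)=\int_\HH\kappa\Phi\,(v^\flat\otimes v^\flat-\frac12\mathsf g)\,dx$,
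where $v^\flat$ is the differential of $d(x,\cdot)$. The vector field has
compact support, so \eqref{eq:div} has mean zero. Its integrand is
$\partial_v(\kappa\Phi)+(J+H(v,v))\kappa\Phi$, with
\[
 J=\sum_i\bigl(2h_i(v,\nabla_w\partial_id)-\tfrac12|h_i|^2\bigr).
\]
In polar coordinates $(\rho,\theta)$ about $x$, put $p_i=h_i(v,v)$ and
$q_i=h_i(v,v^\perp)$. Then $\frac12|h_i|^2=p_i^2+q_i^2$, and
$\Div h_i=0$ gives
$\partial_\theta p_i=\sinh\rho\,\partial_\rho q_i+2\cosh\rho\,q_i$.
Since $\partial_id=\frac12\int_0^dp_i$, we obtain
\[
 J=\frac1{\sinh d}\int_0^d\cosh\rho\sum_iq_i(\rho)q_i(d)\,d\rho,\qquad
 \partial_vd=\frac12\int_0^d\sum_ip_i(\rho)p_i(d)\,d\rho .
\]
In both sums, the term $\gamma=1$ of \eqref{eq:Bergman} is
$b_0\cosh^{-4}((d-\rho)/2)$. Put $T=\tanh(d/2)$. This term contributes
$\bb=b_0(T-T^3/3)$ to $\partial_vd$, and it contributes
$b_0(1-\frac23T^2+\frac13T^4)=\bb'+\bb\coth d$ to $J$. The terms
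$\gamma\ne1$ and the term $H$ make up $E_\kappa$.
\end{proof}

\subsection{Two identities on the hyperbolic plane}

Put $\phi^\circ=\frac12(\phi''-\phi'\coth d)$ and
$c(s)=-2\bb(\infty)/(1+s)$.

\begin{lemma}\label{lem:model}
Locally uniformly in $1/2\le\Re s<1$,
\begin{align}
 B_v(G_{0,w},\phi_x)-\bb\phi'
 &=\bb(\infty)\frac{1-s}{1+s}\cdot\frac{1+o(1)}{2\pi G_0(d)\sinh d}
 \qquad(d\to\infty),\label{eq:model1}\\
 B_v(G_{0,w},\phi_x)+B_v(\phi_w,G_{0,x})-\bb\phi'
 &=\bigl(c(s)-c(1-s)\bigr)\phi^\circ(d).\label{eq:model2}
\end{align}
\end{lemma}

\begin{proof}
A bounded TT tensor $h$ on $\HH$ preserves the curvature to first order,
so it changes the resolvent kernel only through the distance. Thus, for
$\Re s>1/2$,
\begin{equation}\label{eq:freevar}
 \int_\HH h(\nabla G_{0,x},\nabla G_{0,y})
 =\tfrac12G_0'(d(x,y))\int_{[x,y]}h .
\end{equation}
In particular $B_v(G_{0,w},G_{0,x})=\bb G_0'$.

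The functional $B_v(G_{0,w},U)$ depends only on the $\cos2\theta$
component of $U$ about $w$. On eigenfunctions it is therefore a multiple
of $\Hess_0U(v,v)$. To find the multiple, divide the last identity by
$G_0(d)$ and let $d\to\infty$. Then $G_{0,x}/G_0(d)$ tends to a plane
wave $U$ with $\Hess_0U(v,v)=s(s+1)/2$, and the right side tends to
$-s\bb(\infty)$. Hence $B_v(G_{0,w},\phi_x)=c(s)\phi^\circ$. Both
identities extend analytically to $0<\Re s<1$.

The radial equation gives
$\phi^\circ=-\phi'\coth d-\frac12s(1-s)\phi$. So the left side of
\eqref{eq:model1} is
$\bb(\infty)\frac{1-s}{1+s}(\phi'+s\phi)+O(e^{-2d}|\phi'|)$, and the
Wronskian in \eqref{eq:G0} proves \eqref{eq:model1}. Finally, subtract
the identities $B_v(G_{0,w},G_{0,x})=\bb G_0'$ at $s$ and at $1-s$. This
gives
$\bb\phi'=B_v(\phi_w,G^{(s)}_{0,x})+B_v(G^{(1-s)}_{0,w},\phi_x)$, which
proves \eqref{eq:model2}.
\end{proof}

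\subsection{The variation of the Green function}

Let $c_1\le1/100$ be a small absolute constant and let $K\ge1$. We work
in the domain
\[
 \mathcal D=\bigl\{z=\tfrac14-a^2+ib:\ Kg^{-1/3}\le a\le0.46,\quad
 c_1\sqrt{a/g}\le b\le a^2/100\bigr\}.
\]
Here $|\eta|\asymp a\le\Re\eta\le0.47$. Estimates are uniform in $z$ and
$K$. Let $k$ be $G_0$ cut off smoothly between distances $R$ and $R+1$.
Define
\[
 G^R(x,y)=\sum_\gamma k(d(x,\gamma y)),\qquad D=G-G^R,\qquad
 \Lambda=\sup|D|,\qquad \epsilon_g=g^{-0.44}.
\]
Let $Y$ be regular. By (R3), $(\Delta-z)G^R=I+\mathcal E$, where the
kernel $\mathcal E$ is $O(\epsilon_g)$. Thus $D=-G\mathcal E$ is smooth
and symmetric, and it solves the eigenvalue equation up to
$O(\epsilon_g)$. Elliptic regularity gives
\begin{equation}\label{eq:elliptic}
 |D(x,y)|+|\nabla_xD(x,y)|\le C\int_{B(x,1)}|D_y|+C\epsilon_g .
\end{equation}
The exponents $-s$ and $s-1$ of the radial equation have real part at
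most $-0.03$. Hence, in $C^1$ as functions of $\rho\ge0$,
\begin{equation}\label{eq:mean}
 \text{mean of }D_y\text{ over }\partial B(x,\rho)
 =\phi(\rho)D(x,y)+O(\epsilon_g).
\end{equation}

\begin{lemma}\label{lem:varD}
On a regular surface,
\[
 \partial_vD(x,y)=B_v(G^R_x,D_y)+B_v(D_x,G^R_y)+B_v(D_x,D_y)+O(\epsilon_g).
\]
\end{lemma}

\begin{proof}
We must bound
\[
 \partial_vG^R(x,y)-B_v(G^R_x,G^R_y)=\sum_\gamma\Bigl[\partial_vk(d(x,\gamma y))
 -\int_\HH h_v(\nabla k_x,\nabla k_{\gamma y})\Bigr].
\]
Put $\tilde k=G_0-k$, so that $|\nabla\tilde k|\le Ce^{-R/2}$. By (R3),
$|h_v|\le C$ and $\int_{B(x,\rho)}|h_v|\le\LL(1+e^{\rho-R})$. Hence
$\int|h_v||\nabla k_x|\le\LL$ and
$\int|h_v||\nabla\tilde k_x|^2\le\LL e^{-R}/a\le e^{-R/2}$. With $G_0$ in
place of $k$, each bracket vanishes by \eqref{eq:freevar}. So each
bracket is at most $\LL e^{-R/2}$, and at most $\LL$ of them have
$d(x,\gamma y)\le R+2$.

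In the other brackets only the integral remains. Its integrand is
supported in $B(x,R+1)$ and is at most
$Ce^{-R/2}|h_v|\bigl(1+d(x,\cdot)^{-1}+d(\gamma y,\cdot)^{-1}\bigr)$. At
each point, at most $\LL$ of these integrands are nonzero. Their total is
again at most $\LL e^{-R/2}\le\epsilon_g$.
\end{proof}

\section{A local law at the spectral edge}\label{sec:local}

We apply Lemma~\ref{lem:ibp} twice. With $\kappa$ supported at distance
$t$, it bounds $D$ in terms of its mean. With $\kappa$ supported at
bounded distance, it shows that the mean is small.

Let $\av_\rho$ denote the average over pairs $(x,y)$ at distance $\rho$
in $\Gamma\backslash(\HH\times\HH)$. Let $\av_\infty$ denote the average
over $Y\times Y$. Put
\[
 \sigma=(ga)^{-1/2}+g^{-2/5},
\]
with $a=\eta$ when $\eta$ is real.

\begin{theorem}[Local law]\label{thm:local}
For each $\delta_0>0$ there are $K$ and sets
$\mathcal G_g\subset\mathcal M_g$ of regular surfaces, of probability at
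least $1-2\delta_0$, with the following properties. On $\mathcal G_g$ one
has $\lambda_1\ge1/4-K^2g^{-2/3}$. For every $p\ge1$, all real
$\eta\in[2Kg^{-1/3},1/4]$ and all $0\le\rho\le\infty$,
\[
 \E\bigl[\ind_{\mathcal G_g}\av_\rho|D|^p\bigr]\le C_p\sigma^p .
\]
\end{theorem}

For $z\in\mathcal D$ and a large fixed integer $m$, define
\[
 r=\av_x(G-G_0)(x,x),\qquad
 \psi=\omega\cdot\max\{1,\ g^{1/10}\Lambda,\ |r|/\sigma\}^{-m}.
\]
The quantities $D$ and $r$ and their derivatives are bounded by a fixed
power of $g$. When $m$ is large in terms of the moment being estimated,
the region $\Lambda>g^{-1/20}$ contributes an arbitrarily small power of
$g$ to the expectations below. So does the additive error in
Lemma~\ref{lem:cutoff}. We discard these contributions and assume
$\Lambda\le g^{-1/20}$ in pointwise estimates.

By (R3), $|\Im G^R(y,y)|\le Cb/a$. The Ward identity
$\|G_y\|_2^2=\Im G(y,y)/b$ and the bound $1/(gb)\le C\sigma$ give
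\begin{equation}\label{eq:ward} \av|G_y|^2+\av|D_y|^2\le C\bigl(\sigma^2+\sigma|D(y,y)|\bigr).
\end{equation}
By (R3) and (R4), $r=\av_0D+O(\epsilon_g)$.

The mean value property also gives $r=\av_x\int\kappa_1(d)(G-G_0)\,dw$,
for a smooth $\kappa_1$ supported at fixed distances below half the
systole. Differentiate this expression. The variation of $d$, and the
singular parts of $B_v(G_x,G_w)$, contribute $O(1/g)$. For the rest, use
Cauchy--Schwarz, elliptic regularity and \eqref{eq:ward}. The result, for
any unit vector $v$ at a point $w$, is
\begin{equation}\label{eq:dr}
 |\partial_vr|\le C\int_\HH e^{-2d(w,w')}
 \bigl(\sigma^2+\sigma|D(w',w')|\bigr)\,dw' .
\end{equation}

\subsection{Moments of the Green function}

\begin{proposition}\label{prop:moments}
If $p\ge10^4$ is even and $m\ge m(p)$, then
$\E[\psi\av_\rho|D|^p]\le C\sigma^p$ for all $z\in\mathcal D$ and
$0\le\rho\le\infty$.
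\end{proposition}

\begin{proof}
Put $f(\rho)=\E[\psi\av_\rho|D|^p]^{1/p}$ and
$f_*=\sigma+\sup_\rho f(\rho)$. By (R1), circle averages of radius $\rho$
have norm at most $Ce^{-c\rho}$ on functions of mean zero. Applying
\eqref{eq:elliptic} in both variables, we find a constant $C_1$ with
\begin{equation}\label{eq:far}
 f(\rho)\le Cf(\infty)+C\sigma\qquad(\rho\ge C_1\log g).
\end{equation}

Fix $\rho\le C_1\log g$ or $\rho=\infty$. Choose $x$ uniformly in $Y$. If
$\rho$ is finite, choose $y\in\HH$ with density $\chi$ proportional to
$e^{-2|d(x,y)-\rho|}$. If $\rho=\infty$, choose $y$ uniformly in $Y$ and
put $\chi=1/A$. Let $\|\cdot\|$ be the $L^p$ norm for this choice and the
measure $\psi\,d\PP$. By \eqref{eq:elliptic},
$f(\rho)\le C\|D\|+C\sigma$ and $\|\Lambda\|\le Cg^{2/p}f_*$. Also
$\|r\|\le\sigma$. Hence
\[
 \Lambda':=e^{-t/4}\Lambda+g^{-2/5}\qquad\text{satisfies}\qquad
 \|\Lambda'\|\le\sigma+o(f_*).
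\]

\emph{Shell averages.} Choose $w$ uniformly in the shell
$t\le d(x,w)\le t+1$, and then choose $w'$ with density proportional to
$e^{-2d(w,w')}$. Let $\langle U\rangle_q$ be the $L^q$ norm of $U(w')$.
The law of $w$ is at most $C$ times the law of $w'$. For fixed $L\ge0$,
\begin{equation}\label{eq:shell}
 \Bigl\langle\sum_{\gamma:\,d(x,\gamma y)\ge L}|\nabla k_{\gamma y}|
 \Bigr\rangle_{3/2}\le Ce^{-t/2}\bigl(e^{-L/7}+o(1)\bigr).
\end{equation}
Indeed, by \eqref{eq:circle} with $\alpha=3/4$, a lift at distance $d'$
from $x$ contributes at most $Ce^{-t/2}(1+d')e^{-d'/6}$. We sum this over
$d'\le R/2$ using (R3). The remaining lifts contribute at most
$\LL e^{-R/8}$ at points of $B(x,R/4)$. The point $w'$ leaves that ball
with probability $O(e^{t-R/4})$.

\emph{The identity.} Let $\kappa$ be a multiple of $G_0$ times a bump
function on $[t,t+1]$. By \eqref{eq:model1}, we can choose it so that
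\[
 \int_\HH\kappa\,\bigl(B_v(G_{0,w},\phi_x)-\bb\phi'\bigr)\,dw=1,\qquad
 |\kappa|+|\kappa'|\le Ce^{-t/2}.
\]
Apply \eqref{eq:ibp} to $\Phi=\int D(w,y)\Psi\,dy$, where
$\Psi=\psi\chi\,\overline D|D|^{p-2}(x,y)$. Expand $\partial_vD(w,y)$ by
Lemma~\ref{lem:varD}, and separate the term $G_{0,w}$ from $G^R_w$. The
main coefficient of $\Psi$ is
\[
 \int_\HH\Bigl\{\kappa\,B_v(G_{0,w},D_y)
 +\frac{(\bb\kappa\sinh d)'}{\sinh d}D_y(w)\Bigr\}dw .
\]
This functional of $D_y$ is invariant under rotations about $x$. By
\eqref{eq:mean}, it equals $D(x,y)+O(e^{t/2}\epsilon_g)$. We keep the
term
\[
 P(x,y)=\int_\HH\kappa\,B_v(D_w,G^R_y)\,dw
\]
for later, and bound the others as follows.

First, $E_\kappa$ has integral at most $\LL e^{-t/2}$, by
Lemma~\ref{lem:sparse}. By \eqref{eq:circle} and (R3),
$|B_v(G^R_w-G_{0,w},D_y)|\le\LL\ee(w)(\Lambda+\epsilon_g)$, and
Lemma~\ref{lem:sparse} applies again. The term $B_v(D_w,D_y)$ and the
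error in Lemma~\ref{lem:varD} contribute at most
$Ce^{t/2}(\Lambda^2+\epsilon_g)$. All of these are $O(\Lambda')$.

Second, we differentiate the weights in $\Psi$. The shell covers $Y$ at
most $\LL$ times. Hence $|\partial_v\log\omega|$ has integral at most
$\LL$ over the shell. For finite $\rho$, $|\partial_v\log\chi|$ has
integral at most $\LL\,d(x,y)$, and pairs with $d(x,y)>\log^2g$ have
negligible weight. By \eqref{eq:dr},
$|\partial_vr|/\sigma\le C(\sigma+\Lambda)$. These terms contribute
$O(\Lambda')|\Psi|$. The derivative of $\Lambda$ enters only when
$\Lambda\ge g^{-1/10}$. Almost everywhere it is the derivative of
$|D(x_1,y_1)|$ at one maximizing pair. Lemma~\ref{lem:varD} and
\eqref{eq:shell} for $x_1$ and $y_1$ bound its contribution by
$C(\langle D_y\rangle_3+\Lambda')|\Psi|$.

Third, we differentiate $D(x,y)$ in $\Psi$. Lemma~\ref{lem:varD},
\eqref{eq:elliptic}, \eqref{eq:shell} and H\"older's inequality with
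exponents $6,3/2,6$ give
\[
 \int|\kappa|\,|D_y(w)|\,|\partial_vD(x,y)|\,dw\le
 C\langle D_y\rangle_6\bigl(\langle D_x\rangle_6+\langle D_y\rangle_6
 +\Lambda'\bigr).
\]
The norms of $\langle D_x\rangle_6$ and $\langle D_y\rangle_6$ are at
most $f_*$. One more use of H\"older's inequality yields
\begin{equation}\label{eq:stein}
 f(\rho)^2\le Cf_*\bigl(\|\langle D_y\rangle_6\|+\|P\|+\sigma+o(f_*)\bigr).
\end{equation}

\emph{The term $P$.} We show that $\|P\|\le C\sigma+o(f_*)$. It suffices
to prove $\|P\|\le C_\delta\sigma+\delta f_*$ for each fixed $\delta>0$.
By \eqref{eq:shell}, the lifts of $y$ outside $B(x,L)$ contribute at most
$\delta f_*/3$ if $L$ is large. The number of other lifts is bounded in
terms of $L$. In their terms, cut $h_v^0$ off smoothly at a large fixed
distance $L'$ from $w$, at a further cost $\delta f_*/3$. Then integrate
by parts in $w'$. Each of these terms becomes
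\[
 \int_t^{t+1}\!\int_0^{L'+1}\!\iint
 \Theta(d,\rho',\theta,\theta')\,D(w,w')\,d\theta\,d\theta'\,d\rho'\,dd .
\]
Here $\theta$ is the direction of $w$ at $x$, and $(\rho',\theta')$ are
the polar coordinates of $w'$ relative to $v$. The function $\Theta$ and
its angular derivatives are bounded uniformly in $t$ and in the lift. To
see this for $\theta$, rotate the lift about $x$ instead of rotating $w$.
We may therefore expand $\Theta$ in a Fourier series in
$(\theta,\theta')$, with uniformly summable coefficients.

Each $\theta'$-mode of $D(w,w')$ is a function of $v$ on the unit tangent
bundle, of fixed weight under rotation. We use Ratner's theorem
\cite{Rat}: if $\lambda_1\ge1/10$, the correlation under the geodesic
flow of two $L^2$ unit vectors of fixed weights, one of mean zero, tends
to zero uniformly in $Y$. By interpolation with $L^\infty$, each Fourier
mode therefore has norm $o(f_*)$ once its mean is removed. The only
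nonzero mean is $\av_{\rho'}D$, which equals
$\phi(\rho')r+O(\epsilon_g)$ by \eqref{eq:mean}. This proves the claim.

\emph{Iteration.} For finite $\rho$, the pair $(w',y)$ is uniformly
distributed given its distance. That distance exceeds $\rho+t/2$ with
probability $1-o(1)$. Put $a_j=\sup_{\rho\ge jt/2}f(\rho)/f_*$. Then
\eqref{eq:stein} and \eqref{eq:far} give
\[
 a_j^2\le C\bigl(a_{j+1}+\sigma/f_*+o(1)\bigr),\qquad
 a_J\le C\bigl(f(\infty)+\sigma\bigr)/f_*
\]
for a fixed $J$ and all $j<J$.

For $\rho=\infty$, note that $\langle D_y\rangle_6^6$ is a radial average
of $|D_y|^6$. By (R1) and interpolation, this averaging operator has norm
$o(1)$ on functions of mean zero in $L^{p/6}$. Hence
\[
 \|\langle D_y\rangle_6\|\le\|(\av|D_y|^6)^{1/6}\|+o(f_*)
 \le C(\sigma f_*)^{1/8}f_*^{3/4}+o(f_*).
\]
The second step interpolates $L^6$ between $L^2$ and $L^{18}$ and uses
\eqref{eq:ward}. Suppose that $\sigma/f_*\to0$ along a sequence. Then
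\eqref{eq:stein} gives $f(\infty)/f_*\to0$, and therefore $a_0\to0$. This
contradicts $a_0=1-\sigma/f_*$.
\end{proof}

\subsection{The self-consistent equation}

\begin{proposition}\label{prop:loop}
For large $m$ and $z\in\mathcal D$, one has
$\E[\psi|r|^{30}]\le C(\sigma^3/a)^{15}$.
\end{proposition}

\begin{proof}
Put $\widetilde G=G-G_0$, a kernel on $\HH\times\HH$. Fix a bump function
$\kappa\ge0$ supported at small distances, below half the systole. Since
$\phi^\circ(d)\sim z(z+2)d^2/16$ at zero, we may assume
$|\int\kappa\phi^\circ|\ge c$. Apply \eqref{eq:ibp} to
$\Phi=\widetilde G(x,w)\Psi$, with $\Psi=\psi\,\overline r|r|^{28}$. By
\eqref{eq:freevar},
\[
 \partial_v\widetilde G(x,w)=B_v(G_{0,w},\widetilde G_x)
 +B_v(\widetilde G_w,G_{0,x})+B_v(\widetilde G_x,\widetilde G_w)
 +O(\ee(w)^2).
\]

Each term of \eqref{eq:ibp} that is linear in $\widetilde G$, apart from
the one containing $E_\kappa$, is a radial functional about $x$ or about
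$w$. Its kernel decays like $e^{-5\rho/2}$. The circle means of
$\widetilde G_x$ equal $\widetilde G(x,x)\phi(\rho)$ for
$\rho<2\inj(x)$, and $\nabla\widetilde G_x$ has bounded integral over
unit balls. By \eqref{eq:model2} and (R4), these terms add up to
\[
 r\,\bigl(c(s)-c(1-s)\bigr)\int_\HH\kappa\phi^\circ+O(g^{-0.9}).
\]
The coefficient of $r$ has modulus at least $ca$. The term containing
$E_\kappa$ is also $O(g^{-0.9})$.

On the unit ball about $w'$, the gradients of $\widetilde G_x-D_x$ and
$\widetilde G_w-D_w$ have $L^1$ norm at most
$\LL\min\{1,\ee(w)e^{d(w,w')/2}\}$. Their singularities are separated, so
their product obeys the square of this bound. Using \eqref{eq:elliptic},
we get
\[
 |B_v(\widetilde G_x,\widetilde G_w)|\le
 C\int e^{-2d(w,w')}|D(w,w')|^2\,dw'+\LL\ee(w)^2+C\epsilon_g^2 .
\]
Let $\|\cdot\|$ be the norm of $L^{30}(\psi\,d\PP)$. By
Proposition~\ref{prop:moments}, the average of this term has norm at most
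$C\sigma^2$.

It remains to bound the average of $|\widetilde G|\,|\partial_v\Psi|$.
The cutoff $\omega$ contributes $\LL g^{-1}|\Psi|$. The derivative of
$\Lambda$ enters only on $\{\Lambda\ge g^{-1/10}\}$, which is negligible
by Proposition~\ref{prop:moments} with large $p$. The derivative of $r$
contributes the average of $C\psi|r|^{28}|\widetilde G||\partial_vr|$.
Here $|\widetilde G|\le|D|+\LL\ee$. By Cauchy--Schwarz, \eqref{eq:dr} and
Proposition~\ref{prop:moments}, the average of
$|\widetilde G||\partial_vr|$ has norm at most $C\sigma^3$. Altogether,
up to an arbitrarily small power of $g$,
\[
 a\|r\|^{30}\le C\sigma^2\|r\|^{29}+C\sigma^3\|r\|^{28}.
\]
Since $\|r\|\le\sigma$, we conclude that $a\|r\|^2\le C\sigma^3$.
\end{proof}

\subsection{Continuity in the spectral parameter}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The Ward identity gives $|r'(z)|\le|r|/b+C/a$. Take a coarse net in
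$\mathcal D$ whose mesh is a small multiple of $c_1\sqrt{a/g}$. It has
$O(ga^3)$ points in each dyadic range of $a$. Take also a fine net of
mesh $g^{-C}$. Both nets contain the corner $z_0$ at which $a$ and $b$
are largest. Remove from $\{\omega=1\}$ the events
\begin{align*}
 &\Lambda\le g^{-1/10},\quad\tfrac14(ga)^{-1/2}\le|r|\le\sigma
 &&\text{at a point of the coarse net},\\
 &g^{-1/5}\le\Lambda\le g^{-1/10},\quad|r|\le\sigma
 &&\text{at a point of the fine net}.
\end{align*}
On these events $\psi=1$. By Proposition~\ref{prop:loop}, an event of the
first kind has probability at most $C(g\sigma^3)^{15}\le C(ga^3)^{-3}$.
These add up to at most $CK^{-6}$. By Proposition~\ref{prop:moments} with
large $p$, the events of the second kind have total probability $o(1)$.
Fix $K$ large, and let $\mathcal G_g$ be the set that remains.

At $z_0$ we have $\|G_x\|_2\le C$ and
$\|\mathcal E_y\|_2\le\LL e^{-0.46R}$. Thus $\Lambda\le g^{-0.41}$ and
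$|r|\le\sigma$ there. Now suppose that $\Lambda\le2g^{-1/5}$ and
$|r|\le\sigma$ at a point of the coarse net. Then
$|r|<\frac14(ga)^{-1/2}$ at that point. The bound on $r'$ gives
$|r|\le\frac12(ga)^{-1/2}$ on the adjacent cells. Stepping through the
fine net keeps $\Lambda\le2g^{-1/5}$ on those cells. By connectedness,
both bounds hold throughout $\mathcal D$. In particular $\psi=1$ on
$\mathcal G_g$ for every $z\in\mathcal D$.

Take $b=c_1\sqrt{a/g}$. If $1/4-a^2$ were an eigenvalue, then
\[
 \frac1{Ab}\le\Im r+\Im G_0(0)\le\bigl(\tfrac12+Cc_1\bigr)(ga)^{-1/2}
\]
with an absolute $C$. This is false for small $c_1$. Together with (R1),
it proves the bound on $\lambda_1$.

Finally, let $a\in[2Kg^{-1/3},1/4]$. No eigenvalue lies within $b$ of
$1/4-a^2$. By the spectral expansion, replacing $z=1/4-a^2+ib$ by its
real part changes $G(x,y)$ by at most
\[
 \Im G(x,x)+\Im G(y,y)\le C\sigma+|D(x,x)|+|D(y,y)| .
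\]
It changes $G^R$ by $O(b/a)=O(\sigma)$. Now apply
Proposition~\ref{prop:moments}.
\end{proof}

\section{Cusps as independent punctures}\label{sec:coupling}

We compare the Weil--Petersson volume forms before and after puncturing.
A pointwise lower bound is enough, because \eqref{eq:MZ} gives the total
mass.

In the disc model write $\zeta=e^{2\pi i(\theta+i\yy)}$, and let $\rho$
be the distance to the origin. Then $\yy\sim e^{-\rho}/\pi$ as
$\rho\to\infty$. The complete hyperbolic metric
$(d\theta^2+d\yy^2)/\yy^2$ of the punctured disc is $1+W_0$ times the
metric of the disc, where
\[
 1+W_0=\Bigl(\frac{\sinh2\pi\yy}{2\pi\yy}\Bigr)^2,\qquad
 \int_\HH W_0=2\pi,\qquad
 V_0:=\frac{W_0}{1+W_0}\asymp\min\{1,\yy^2\}.
\]
Let $X=Y\setminus\{x_1,\dots,x_n\}$, and let its complete hyperbolic
metric be $1+W$ times that of $Y$. Let $W_j$ and $V_j$ be the translates
of $W_0$ and $V_0$ to all lifts $j$ of all punctures. The Schwarz lemma
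gives
\begin{equation}\label{eq:schwarz}
 \max_jW_j\le W\le\prod_j(1+W_j)-1 .
\end{equation}
For the upper bound, note that the product defines a complete metric of
curvature at least $-1$. Let $d_i$ be the distance from a lift of $x_i$
to the nearest other lift of any puncture, and put $d_*=\min_id_i$.

\begin{proposition}[Coupling]\label{prop:coupling}
Let $n=o(\sqrt g)$. Let $Y$ have the Weil--Petersson law, and let the
$x_i$ be independent uniform points of $Y$. The total variation distance
between the law of $X$ and $\PP_{g,n}$ tends to zero.
\end{proposition}

\begin{proof}
Let $\varrho$ be the density of the volume form of $\mathcal M_{g,n}$
with respect to the volume form of $\mathcal M_g$ and $n$ copies of area.
By \eqref{eq:MZ}, $V_{g,n}\sim(2\pi A)^nV_{g,0}$. It therefore suffices
to prove $\log\varrho\ge n\log2\pi-o_P(1)$ for regular $Y$. Let $\Xi$ be
the sum of $e^{-3d/2}$ over the distances from one lift of each $x_i$ to
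all other lifts of punctures. By (R3) and (R4), its mean is at most
$Cn^2/g+\LL ng^{-0.9}$. Thus $\Xi\to0$ and $d_*\to\infty$ in probability.

\emph{A Gram determinant.} Cotangent vectors at $X$ are quadratic
differentials with at most simple poles at the $x_i$, and
$\|q\|_X^2=\int_Y|q|^2/(1+W)$. They pair with Beltrami differentials by
$\int\mu q\,d\Re\zeta\,d\Im\zeta$. In an orthonormal coframe
$(\alpha_j)$, the symplectic form $\sum d\ell\wedge d\tau$ equals
$i\sum\alpha_j\wedge\overline{\alpha_j}$; see \cite{Wol}.

Let $q_i$ be the Poincar\'e series of $d\zeta^2/\zeta$, centred at $x_i$.
On the fibre over $Y$, the covector $-q_i/\pi$ restricts to $d\zeta$ at
$x_i$, and there $i\,d\zeta\wedge d\overline\zeta$ is half the area form.
Hence $\varrho$ is $(\pi^2/2)^n$ divided by the Gram determinant, on $X$,
of the $q_i$ and an orthonormal basis of holomorphic differentials on
$Y$. Let $\Pi$ be the projection onto the latter space. Put $V=W/(1+W)$
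and $\mathcal T=\Pi V\Pi$. The Hadamard--Fischer inequality gives
\begin{equation}\label{eq:gram}
 \varrho\ge\frac{(\pi^2/2)^n}{\det(1-\mathcal T)\prod_i\|q_i\|_X^2}.
\end{equation}
On the punctured disc, $\|\zeta^kd\zeta^2\|^2=\pi/(2(k+2)^3)$ for
$k\ge-1$. On the disc, the value is $\pi/(2(k+1)(k+2)(k+3))$ for $k\ge0$.
Unfold $\|q_i\|_X^2$. Use \eqref{eq:schwarz} on the diagonal terms and
\eqref{eq:circle} on the others. This gives
$\prod\|q_i\|_X^2\le(\pi/2)^ne^{C\Xi}$. For the punctured disc, the
operator $\mathcal T$ has eigenvalues $t_k=(k+2)^{-2}$, $k\ge0$, and
$\prod(1-t_k)=1/2$. It remains to prove
\begin{equation}\label{eq:det}
 \log\det(1-\mathcal T)\le n\sum_k\log(1-t_k)+o_P(1).
\end{equation}

\emph{The trace.} Put $\Omega=\prod_j(1+W_j)$. By Gauss--Bonnet,
$\int_YW=2\pi n=\int_Y\sum W_j$. Therefore
\[
 \int_Y\Bigl(\frac1{1+W}-\frac1\Omega\Bigr)\le\int_Y(\Omega-1-W)
 =\int_Y\Bigl(\Omega-1-\sum W_j\Bigr)
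 \le C\int_Y\sum_{j\ne j'}W_jW_{j'}\le C\Xi .
\]
Also $1-1/\Omega\ge\sum V_j-\sum_{j\ne j'}V_jV_{j'}$. Hence
$\int_YV\ge n\int_\HH V_0-C\Xi$. The diagonal of the kernel of $\Pi$
differs from its value on $\HH$ by $O(\ee^2)$, and $\int\ee^2V$ has mean
at most $Cn\av\ee^2=o(1)$. Thus $\Tr\mathcal T\ge n\sum t_k-o_P(1)$.

\emph{The concave part.} The function $\varphi(x)=x+\log(1-x)$ is
nonpositive, decreasing and concave on $[0,1)$. The discs about the $x_i$
of radii $r_i=\min\{d_i/2,\,0.18\log g\}$ are embedded and disjoint. Let
$V'$ equal the translate of $V_0$ on each disc, and zero elsewhere. Then
$V'\le V$, so
$\Tr\varphi(\mathcal T)\le\Tr\varphi(V'^{1/2}\Pi V'^{1/2})$.

The sections $V'^{1/2}\zeta^kd\zeta^2$ on the individual discs are
orthogonal. By Jensen's inequality, the last trace is at most
$\sum_{i,k}\varphi(t_{ik})$, where the $t_{ik}$ are the corresponding
diagonal entries. Truncating $V_0$ lowers $t_k$ by at most
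$C\min\{t_k,(k+1)^3e^{-5r_i}\}$. The terms $\gamma\ne1$ in the kernel of
$\Pi$ change it by at most $Ce^{2r_i}\ee(x_i)^2$. Since $\varphi$ is
concave and $|\varphi'(t_k)|\le2t_k$,
\[
 \Tr\varphi(\mathcal T)\le n\sum_k\varphi(t_k)
 +C\sum_i\bigl(e^{-3r_i}+g^{0.36}\ee(x_i)^2\bigr).
\]
The last sum is at most $\Xi+O_P(ng^{-0.54})=o_P(1)$. Combined with the
trace bound, this proves \eqref{eq:det}. Then \eqref{eq:gram} gives the
result.
\end{proof}

\section{Reduction to a random matrix}\label{sec:reduction}

A puncture is a perturbation with a resonance at $1/4$. We show that it
acts, to leading order, as a point interaction of strength
$2/(\pi\eta)$.

From now on $Y$ is conditioned on $\mathcal G_g$, and the $x_i$ are
independent and uniform. By Proposition~\ref{prop:coupling}, it is enough
to prove the main theorems in this model and then let $\delta_0\to0$. We
assume that $\eta$ is real and that
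\begin{equation}\label{eq:regime}
 n=o(\sqrt g),\qquad\eta\to0,\qquad g\eta^3\to\infty,\qquad n=O(g\eta^3).
\end{equation}
Put $\lambda=1/4-\eta^2$. A subscript $\eta$ on $G$ or $D$ indicates the
spectral parameter. Since $\sigma\le2\eta(g\eta^3)^{-1/3}$,
Theorem~\ref{thm:local} and (R4) give
\begin{equation}\label{eq:points}
 \max_{i,j}|D(x_i,x_j)|=o_P(\eta n^{-1/4}),\qquad
 \max_i\ee(x_i)^2=O_P(\eta^2g^{-1/15}).
\end{equation}
Let $d$ denote distance in $Y$, and let $\eta'\asymp\eta$. By (R3),
\begin{equation}\label{eq:GR}
 |G^R|\le C(1+d)^Ce^{-d/2}+C\log_+(1/d),\qquad
 |G^R_{\eta'}-G^R_\eta|\le C\eta(1+d)^Ce^{-d/2}.
\end{equation}
The eigenvalue bound in Theorem~\ref{thm:local} gives
$\|G\|\le(1+o(1))\eta^{-2}$. For $\eta'<\eta$ it also gives
\begin{equation}\label{eq:G2}
 G_\eta^2\le(1+o(1))\frac{G_{\eta'}-G_\eta}{\eta^2-\eta'^2}.
\end{equation}
Hence all moments of $\eta\,G^2(x,x)$, for a uniform point $x$, are
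bounded. Here $G^2$ is the square of the operator.

\subsection{One cusp}

Put $\tau=\log\yy$, $\widetilde W=W_0(1+|\tau|)^4$ and
$\mathcal H=L^2(\HH,\widetilde W\,dA)$. The weight $\widetilde W$ is
integrable, and
\[
 \ell(f)=\frac14\int_\HH W_0\sqrt\yy\,f
\]
is a bounded functional on $\mathcal H$. We have
$(\Delta-\frac14)\sqrt\yy=\frac14W_0\sqrt\yy$. At infinity,
$\sqrt\yy\sim\frac2{\sqrt\pi}G_0^{(1/2)}$. Green's formula therefore gives
\begin{equation}\label{eq:ell}
 \ell(\phi)=2/\sqrt\pi+o(1).
\end{equation}
For a radial potential $0\le V\le CW_0$, put
$\mathcal A=V^{1/2}G_0V^{1/2}$ and
$\mathcal Q(\psi)=\int_\HH|\nabla\psi|^2-(\lambda+V)\psi^2$. If
$\|\mathcal A\|<1$, then $V^{1/2}(1-\mathcal A)^{-1}V^{1/2}$ has the
quadratic form
\begin{equation}\label{eq:T}
 T(f)=\int Vf^2+\sup_\psi\Bigl(2\int Vf\psi-\mathcal Q(\psi)\Bigr).
\end{equation}

\begin{lemma}\label{lem:one}
Fix $\delta>0$. In the following cases $\|\mathcal A\|<1$, and the stated
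bounds hold on $\mathcal H$.
\begin{enumerate}
\item[(a)] If $V=\lambda W_0\ind_{\rho<d/2}$ with $e^{-d}\le\eta^{5/4}$,
then $T\ge\frac{1-\delta}{2\eta}\ell'^2$ for a functional $\ell'$ with
$\|\ell'-\ell\|\le\sqrt\eta$.
\item[(b)] Let $V=\lambda'W_0(1+\epsilon\min\{1,1/\yy\})$, with
$\lambda\le\lambda'<1/4$ and $0\le\epsilon\le C\eta^{5/4}$. Then
$T\le C\eta^{-1}\ell^2+C\|\cdot\|^2$, uniformly in $\lambda'$. If
$\lambda'=\lambda$, then
$T\le\frac{1+\delta}{2\eta}\ell^2+C_\delta\|\cdot\|^2$.
\end{enumerate}
If only $\epsilon=o(1)$ is assumed, then (b) holds after a rank-one
change of $\mathcal A$.
\end{lemma}

\begin{proof}
Write $\psi=\sqrt\yy\,\chi$. In the coordinates $(\theta,\tau)$,
\[
 \mathcal Q=\mathcal N+\iint\Bigl(\frac14-\frac{\lambda+V}{1+W_0}\Bigr)\chi^2,
 \qquad\mathcal N=\iint\bigl(\chi_\tau^2+\yy^2\chi_\theta^2\bigr).
\]
Let $\alpha$ be the mean of $\chi$ on the circle $\tau=0$. The zero
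Fourier mode satisfies $|\chi_0(\tau)-\alpha|^2\le|\tau|\mathcal N$. The
other modes are controlled by $\yy^2\chi_\theta^2$. Since
$V_0\le C\min\{1,\yy^2\}$, we obtain
\begin{equation}\label{eq:one}
 \Bigl|\int Vf\sqrt\yy\,(\chi-\alpha)\Bigr|\le C\|f\|\sqrt{\mathcal N},\qquad
 \iint V_0\min\{1,1/\yy\}\chi^2\le C(\alpha^2+\mathcal N).
\end{equation}

In (a), the coefficient of $\chi^2$ is
$\eta^2+\lambda V_0\ind_{\rho\ge d/2}$. For $\chi=e^{-\eta|\tau|}$ we get
$\mathcal Q=2\eta+O(e^{-d})$. The functional $\ell'(f)=\int Vf\psi$
satisfies $\|\ell'-\ell\|^2\le C(\eta^2+e^{-d})$. Insert multiples of
this $\psi$ in \eqref{eq:T}.

In (b), first take $\epsilon=0$ and $\lambda'=\lambda$. The coefficient
of $\chi^2$ is then $\eta^2$, so
$\mathcal Q\ge2\eta\sqrt{1-\delta'}\,\alpha^2+\delta'\mathcal N$ for
every $\delta'\in(0,1)$. For general $\lambda'$ the coefficient is at
least $\eta^2/(1+W_0)$, and the half-line $\tau\le0$ gives
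$\mathcal Q\ge c\eta\alpha^2+c\mathcal N$. By \eqref{eq:one}, the term
containing $\epsilon$ costs at most $C\epsilon(\alpha^2+\mathcal N)$. Now
maximize in \eqref{eq:T}, using \eqref{eq:one} and
$\int V\sqrt\yy f=\ell(f)+O(\eta)\|f\|$.

Apart from the term containing $\epsilon$, the coefficient of $\chi^2$ is
always at least $1/4-\lambda'>0$. Keeping a fraction of it shows that
$\mathcal Q$ dominates a positive multiple of $\int V\psi^2$. Hence
$\|\mathcal A\|<1$. For the last assertion, add $\alpha^2$ to
$\mathcal Q$. This changes $G_0$ by an operator of rank one.
\end{proof}

\subsection{The interaction between cusps}

Let $\iota_i:\HH\to Y$ be a covering map with $\iota_i(0)=x_i$. Let $\KK$
be the operator on $\mathcal H^n$ whose blocks have the kernels
\[
 G^{ij}(w,w')=G(\iota_iw,\iota_jw')-\delta_{ij}G_0(d(w,w')).
\]
Call the index $i$ \emph{isolated} if
$\epsilon_i:=e^{-(d_i+d_*)/2}\le\eta^{5/4}$.

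\begin{lemma}\label{lem:K}
We have $\|\KK\|_{\HS}^2=o_P(n\eta)$, and all but $o_P(n)$ indices are
isolated. If $n^2=O(g\eta^2)$, then $\|\KK\|=o_P(\sqrt\eta)$, and with
high probability all indices are isolated.
\end{lemma}

\begin{proof}
For each $i$, the probability that $e^{-d_i/2}>\eta^{5/4}$ is at most
$C(n/g+g^{-0.9})\eta^{-5/2}=o(1)$. Also $e^{-d_*}=O_P(n^2/g+\eta^2)$ by
\eqref{eq:points}. This proves the statements about isolated indices.

In a diagonal block, $D$ contributes $o_P(\eta^2)$ to the squared
Hilbert--Schmidt norm, uniformly in $i$, by Theorem~\ref{thm:local}. For
the remaining terms, use
\[
 \Bigl|\sum_{\gamma\ne1}k\Bigr|^2\le\LL\sum_{\gamma\ne1}k^2,\qquad
 k^2\le Cg^{0.01}e^{-1.01d}\bigl(1+\log_+^2(1/d)\bigr).
\]
By \eqref{eq:circle} and (R3), they contribute at most
$g^{0.03}\ee(x_i)^2$. Hence $\max_i\|\KK_{ii}\|_{\HS}=o_P(\eta)$.

The images of $\widetilde W\,dA$ under the $\iota_i$ are independent
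random measures on $Y$, each with mean a constant times $dA/A$. For
$i\ne j$ this gives $\E\|\KK_{ij}\|_{\HS}^2\le C/(g\eta)$. The
Hilbert--Schmidt bound follows, since $n/(g\eta^2)\to0$.

Let $\KK'$ be the off-diagonal part. In the expansion of $\Tr\KK'^4$, the
terms with three or four distinct indices have a nonnegative sum. Its
mean is at most
\[
 Cn^3(g\eta)^{-2}+C(n/g)^4\,\E\Tr G^4\le Cn^3(g\eta)^{-2}.
\]
This is $o(\eta^2)$ if $n^2=O(g\eta^2)$. The terms with two indices are
at most $\sum\|\KK_{ij}\|_{\HS}^4$. Fix $L$ and work on the event
$d_*\ge3L$, whose probability tends to one. Either both integration
points lie within $L$ of their centres, and hence at distance at least
$L$ in $Y$, or one of them lies in the tail of $\widetilde W$. By
\eqref{eq:GR} and Theorem~\ref{thm:local}, the mean of these terms on the
event is at most $Cn^2(\sigma^4+e^{-L/2}/g)$. Since $\sigma^4=o(1/g)$ and
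$L$ is arbitrary, $\Tr\KK'^4=o_P(\eta^2)$.
\end{proof}

\subsection{The Green matrix}

Let $\mathbf M$ be the $n\times n$ matrix with zero diagonal and
\[
 \mathbf M_{ij}=\frac4{\pi\eta}\,G(x_i,x_j)\qquad(i\ne j).
\]
Let $\mathsf n(w)$ be the number of its eigenvalues above $w$.

\begin{proposition}[Reduction]\label{prop:reduction}
Assume \eqref{eq:regime} and fix $\delta>0$. The number $N$ of
eigenvalues of $X$ in $(0,\lambda)$ satisfies
\[
 \mathsf n(2+\delta)-o_P(n)\le N\le\mathsf n(2-\delta)+o_P(n).
\]
If $n^2=O(g\eta^2)$, this holds with high probability without the error
terms. If $n/(\pi^2g\eta^3)\to\beta\in[1,\infty)$, then
\begin{equation}\label{eq:endpoint}
 N_0(X)\le\mathsf n(-\beta^{1/6})+Z+o_P(n),\qquad
 \E Z\le Cn\beta^{-1/6},
\end{equation}
with $Z\ge0$ and $C$ independent of $\beta$.
\end{proposition}

\begin{proof}
\emph{Comparison of potentials.} The Dirichlet energy is conformally
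invariant, and $C_c^\infty(X)$ is dense in both $H^1(X)$ and $H^1(Y)$. So
$N+1$ is the negative index of the form $\Delta_Y-\lambda-\lambda W$.
This form is bounded on $H^1(Y)$, by Hardy's inequality. We claim that
\begin{equation}\label{eq:sandwich}
 \sum_jW_j\ind_{\rho_j<d_j/2}\le W\le
 \sum_jW_j\bigl(1+C\epsilon_j\min\{1,1/\yy_j\}\bigr),
\end{equation}
where the sums run over all lifts. The lower bound follows from
\eqref{eq:schwarz}, because the discs are disjoint.

For the upper bound, consider first a point at which all $\yy_j\le1$.
Order the lifts by their distance from it. Then
$W\le\sum_jW_j\prod_{k>j}(1+W_k)$. The lifts with $k>j$ are at distance
at least $d_j/2$ from the point. A $d_*$-separated set has at most
$Ce^{\rho-d_*/2}$ points in a unit annulus of radius $\rho\ge d_*/2$.
Hence $\sum_{k>j}W_k\le C\epsilon_j$. At a point with $\yy_j>1$, compare
instead with the punctured disc of radius $d_j$. The Schwarz lemma gives
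$1+W\le(1+W_j)(1-Ce^{-d_j}/\yy_j)^{-2}$. This proves \eqref{eq:sandwich}.

\emph{The Birman--Schwinger principle.} Replace $\lambda W$ by $\lambda$
times either side of \eqref{eq:sandwich}. This is a sum of periodized
radial potentials, one for each puncture. By additivity of inertia, the
index of the new form is that of $\Delta_Y-\lambda$, which is one, plus
the number of eigenvalues above one of the operator with blocks
$V_i^{1/2}G(\iota_i\cdot,\iota_j\cdot)V_j^{1/2}$. Here $V_i$ denotes the
potential at $x_i$. This operator is $\bigoplus\mathcal A_i$ plus the
contribution of the kernels $G^{ij}$. Conjugating by
$\bigoplus(1-\mathcal A_i)^{-1/2}$ shows that the count equals the number
of eigenvalues above one of
\[
 \mathbf T^{1/2}\KK\,\mathbf T^{1/2},\qquad\mathbf T=\bigoplus T_i .
\]
This number is monotone in $\mathbf T\ge0$. We may therefore insert the
bounds of Lemma~\ref{lem:one}. Each index that is not isolated costs an
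error of bounded rank.

Let $P$ be the rank-$n$ projection of $\mathcal H^n$ determined by
$\ell$. With either bound inserted, we obtain an operator supported on
the range of $P$, with matrix
\[
 \frac{1\pm\delta+o(1)}{2\eta}\,(\ell\otimes\ell)(G^{ij}),
\]
plus an error. In both the operator norm and the Hilbert--Schmidt norm,
the error is at most $C_\delta\eta^{-1/2}\|\KK\|$. By Lemma~\ref{lem:K},
its squared Hilbert--Schmidt norm is $o_P(n)$. If $n^2=O(g\eta^2)$, its
operator norm is $o_P(1)$.

\emph{The matrix entries.} Let $\varphi=\frac14W_0\sqrt\yy$. Radial
convolutions commute with $G$ and $G_0$. So $(\ell\otimes\ell)(G^{ij})$
is the integral of $G^{ij}(\cdot,0)$ against $\varphi*\varphi$, which is
$O(e^{-2.4\rho})$ at infinity. Let $d_\gamma$ be the distances from the
origin to the singularities of $G^{ij}(\cdot,0)$. The mean of this
function over the circle of radius $\rho$ is
\[
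 \phi(\rho)G^{ij}(0,0)+\sum_{d_\gamma<\rho}
 \bigl(\phi(d_\gamma)G_0(\rho)-\phi(\rho)G_0(d_\gamma)\bigr).
\]
Each summand is at most $\phi(\rho)G_0(d_\gamma)$ in absolute value. Thus
\[
 (\ell\otimes\ell)(G^{ij})=\ell(\phi)^2G^{ij}(0,0)
 +O\Bigl(\sum_\gamma e^{-2d_\gamma}\Bigr).
\]
In an isolated row the errors add up to at most $Ce^{-d_i}=o(\eta)$. The
diagonal values $G^{ii}(0,0)$ are uniformly $o_P(\eta)$, by
\eqref{eq:points}. By \eqref{eq:ell}, the matrix above is therefore
$\frac12(1\pm\delta+o(1))\mathbf M$ on the isolated indices, up to
$o_P(1)$ in norm. As $\delta$ is arbitrary, the first two assertions
follow from Weyl's inequalities.

\emph{The endpoint.} We bound the index of
$\Delta_Y-\lambda'-\lambda'W$, uniformly in $\lambda\le\lambda'<1/4$.
Remove the eigenfunctions of $Y$ with eigenvalue at most $1/4+\eta^2$.
Their number is at most $1+4\eta^4\Tr G^2$, which has mean at most
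$Cg\eta^3\le Cn/\beta$. On their orthogonal complement,
\[
 (\Delta_Y-\lambda')^{-1}\le G+2\eta^2G^2 .
\]
The right side is nonnegative on all nonconstant eigenfunctions. Up to
rank one, we may thus repeat the argument with $\KK+\mathcal R$ in place
of $\KK$, where $\mathcal R\ge0$ comes from $2\eta^2G^2$. We have
$\E\Tr\mathcal R\le Cn\eta$. Use the first bound of
Lemma~\ref{lem:one}(b), together with
$\mathcal R\le2P\mathcal RP+2(1-P)\mathcal R(1-P)$. The second of these
terms contributes only $o_P(n)$ eigenvalues. We are left with the
eigenvalues above $1/2$ of $C\mathbf M+\mathbf R$, where $\mathbf R\ge0$
and $\E\Tr\mathbf R\le Cn$. There are at most
$\mathsf n(-\beta^{1/6})+C\beta^{-1/6}\Tr\mathbf R$ of them. This proves
\eqref{eq:endpoint}.
\end{proof}

\section{The spectrum of the Green matrix}\label{sec:matrix}

We first treat a general kernel with small entries. We then truncate the
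Green function and restore the few large entries, which come from close
pairs of cusps.

\subsection{Sampling a kernel}

\begin{lemma}\label{lem:sample}
Let $n\to\infty$. Fix $u>0$, $m\ge0$, $0\le q<u^2$ and an even $p\ge4$.
Let $K$ be a real symmetric kernel on a nonatomic space $(\Omega,\mu)$ of
total mass $n$. Assume that $K(x,x)=0$, $|K(x,y)|\le1$ and
$\|K\|_{\HS}^2\le Cn$, and that $-C\le K\le u-c$ as an operator. Put
\[
 L(x,y)=\langle K_x,(u-K)^{-1}K_y\rangle,\qquad M=K+L .
\]
Suppose that, uniformly outside a set of measure $o(1)$,
\begin{equation}\label{eq:hyp}
 L(x,x)=m+o(1),\qquad\|M_x\|_2^2\le q,\qquad\|M_x\|_p^p=o(1/n).
\end{equation}
Sample $n-O(1)$ independent points $x_i$ from $\mu/n$, and let
$\mathbf K=(K(x_i,x_j))$. Let $(y,y')$ be independent of the sample, with
both marginals at most $C\mu/n$. Then there is $w=u+m+o(1)$ such that
$w-\mathbf K>0$ with high probability, and
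\[
 \sum_{i,j}K(y,x_i)(w-\mathbf K)^{-1}_{ij}K(x_j,y')=L(y,y')+o_P(1).
\]
\end{lemma}

\begin{proof}
Approximating $K$ by a step function, we may take $\Omega$ finite. Call a
positive measure $\nu$ subcritical if $K<1$ on $L^2(\nu)$. For such a
measure put
\[
 M^\nu(x,y)=K(x,y)+\langle K_x,(1-K)^{-1}K_y\rangle_{L^2(\nu)}.
\]
Then $M^{\mu/u}=M$, the kernel $M^\nu-K$ is positive semidefinite, and
$dM^\nu=M^\nu\,d\nu\,M^\nu$. Decreasing $\nu$ keeps it subcritical. So
does adding mass $1/w$ at a point $x'$ with $M^\nu(x',x')<w$. This adds
$M^\nu_{x'}\otimes M^\nu_{x'}/(w-M^\nu(x',x'))$ to $M^\nu$.

\emph{A martingale.} Fix a small $\epsilon>0$. Put $w=u+m+3\epsilon$ and
$T=1+\epsilon/u$. Let $\bar q$ solve $\bar q'=\bar q^2/u^2$ with
$\bar q(0)=q+\epsilon$. It is bounded on $[0,T]$ because $q<u^2$. We
evolve $\nu$ from $\mu/u$, and from now on we write $M=M^\nu$. Norms of
rows and operators always refer to $\mu$. A point $x$ satisfying
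\eqref{eq:hyp} is \emph{alive} until the first failure of one of
\[
 |M(x,x)-m|<2\epsilon,\qquad\|M_x\|_2^2<\bar q,\qquad\|M_x\|_p^p<n^{-1/2}.
\]
The whole process is stopped if $\|M\|$ reaches $n^{1/(4p)}$.

For a living point put $\mathsf p(x)=1/(w-M(x,x))$. This lies between
$1/(u+5\epsilon)$ and $1/(u+\epsilon)$. Points arrive as a Poisson
process of rate $\mu$. An arrival at a living point adds mass $1/w$
there. Between arrivals, $\nu$ decreases at rate $\mathsf p\mu$ on the
living points. Thus $\nu$ stays positive and subcritical up to time $T$,
and $M$ is a martingale with jumps $\mathsf p(x')M_{x'}\otimes M_{x'}$.
For living $x,x'$, positivity of $M-K$ gives $|M(x,x')|\le C$. Integrals
in $x'$ below are over living points.

\emph{Few points die.} Let $j\in\{p,2p\}$. By Taylor's formula, the drift
of $\|M_x\|_p^j$ at a living point is at most
\[
 C\int M(x,x')^2\bigl(\|M_x\|_p^j+\|M_{x'}\|_p^j\bigr)\,d\mu(x').
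\]
Let $Y_j$ be the integral of $\|M_x\|_p^j$ over the points alive at the
start, each frozen at its time of death. Since $\|M_x\|_2\le C$ for
living $x$, the drift of $Y_j$ is at most $CY_j$. By Gr\"onwall's
inequality, $\E Y_p=o(1)$ and $\E Y_{2p}=o(1/n)$ on $[0,T]$. So the third
condition kills a set of mean measure $o(1)$.

In the expansion of $\Tr(M+\mathsf pM_{x'}\otimes M_{x'})^{8p}$, the
terms of second or higher order in the jump are products of moments of
the spectral measure of $M_{x'}$. This measure has bounded mass, so by
H\"older's inequality they are at most
$C\langle M_{x'},(1+M^{8p-2})M_{x'}\rangle$. The drift of $\Tr M^{8p}$ is
therefore at most $C(n+\Tr M^{8p})$. Hence $\E\Tr M^{8p}\le Cn$, and the
process is stopped with probability $O(1/n)$.

For living $x$ and $y$, the entry $M(x,y)$ has no drift. The drift of
$\|M_x\|_2^2$ is
\[
 \int\mathsf p(x')^2M(x,x')^2\|M_{x'}\|_2^2\,d\mu(x')\le\bar q^2/u^2 .
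\]
The jumps of both quantities have the form $M(x,x')U(x')$, where
$|U|\le C$ and $\|U\|_2\le C(1+\|M\|)$. By H\"older's inequality, their
predictable quadratic variations are at most
$Cn^{-1/p}n^{1/(2p)}=Cn^{-1/(2p)}$. Apply the Burkholder--Rosenthal
inequality with exponent $8p$. The first two conditions kill $x$ with
probability at most
\[
 C_\epsilon\Bigl(n^{-2}+\E\int_0^T\ind_{\{x\text{ alive}\}}\|M_x\|_p^p\,d\tau\Bigr).
\]
The integral of this bound over $x$ is $o(1)$. The dead set thus has mean
measure $o(1)$. With high probability, every arrival is at a living
point, and $y,y'$ stay alive. Moreover $M(y,y')$ changes by $o_P(1)$.

\emph{Conclusion.} The last sample point arrives at time $1+o_P(1)$. Then
$\nu=w^{-1}\sum\delta_{x_i}+\mathsf q\mu$, where
$0\le\mathsf q\le C\epsilon$ on living points and $0\le\mathsf q\le1/u$
elsewhere. Subcriticality gives $w-\mathbf K>0$. Since $M\ge K$, we have
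$1+\mathsf q^{1/2}M\mathsf q^{1/2}\ge1/2$ for small $\epsilon$. Removing
$\mathsf q\mu$ therefore changes $M(y,y')$ by at most
\[
 2\|\mathsf q^{1/2}M_y\|_2\|\mathsf q^{1/2}M_{y'}\|_2\le C\epsilon+o_P(1).
\]
What remains is $K(y,y')$ plus the sum in the statement. Let
$\epsilon\to0$ slowly.
\end{proof}

\subsection{The truncated Green function}

Assume \eqref{eq:regime}, with $n\to\infty$ and
$n/(\pi^2g\eta^3)\to\beta<\infty$. On $Y$, take $\mu=(n/A)\,dA$ and
$\widehat K=4G/(\pi\eta)$. As an operator on $L^2(\mu)$,
$\widehat K=(\beta+o(1))\eta^2G$. Put $\kappa=n^{-1/100}$,
$K=\widehat K\ind_{|\widehat K|\le\kappa}$ and $K'=\widehat K-K$.

\begin{lemma}\label{lem:verify}
Let $u>\beta$, put $\xi=\sqrt{1-\beta/u}$, and suppose that
$\beta/(2\xi)<u^2$. With high probability over $Y$,
Lemma~\ref{lem:sample} applies to $K$ with $m=1-\xi$. Moreover
$\max_{i\ne j}|L(x_i,x_j)|=o_P(1)$, and
$\sum_{i\ne j}K'(x_i,x_j)^2=o_P(n)$.
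\end{lemma}

\begin{proof}
We have
\[
 |K'|\le C\eta^{-1}\bigl(|G^R|\ind_{|G^R|>c\kappa\eta}
 +|D|\ind_{|D|>c\kappa\eta}\bigr).
\]
By Theorem~\ref{thm:local}, the second term has Hilbert--Schmidt norm
$O_P(n^{-j})$ for every $j$. Note that $n/(g\eta^2)\le Cg^{-1/6}$. By
\eqref{eq:GR}, the first term has squared row norms at most
$\LL g^{-1/6}$. By Schur's test, its operator norm is at most
$\LL g^{-1/6}/\kappa$. This proves the last assertion. It also gives
$\|K'\|\le Cn^{-1/7}$ with high probability. Using \eqref{eq:G2}, we
obtain
\begin{equation}\label{eq:rows}
 \|K'_x\|_2\le Cn^{-1/7},\qquad\|\widehat K_x\|_2\le C
\end{equation}
outside a set of measure $O_P(n^{-j})$, for every $j$. The operator
hypotheses of Lemma~\ref{lem:sample} follow.

The resolvent identity gives
\[
 \widehat L:=\widehat K(u-\widehat K)^{-1}\widehat K
 =\frac4{\pi\eta}(G_{\eta_*}-G_\eta),\qquad\eta_*=(\xi+o(1))\eta .
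\]
The right side is the kernel of $\widehat L$ with respect to $\mu$. The
following statements hold outside a set of $x$ of measure $o_P(1)$, with
$p=200$. By \eqref{eq:G0}, (R4) and Theorem~\ref{thm:local},
$\widehat L(x,x)=1-\xi+o(1)$. Applying \eqref{eq:G2} at $\eta_*$, with
$\eta'/\eta_*$ close to one, gives
$\|(\widehat K+\widehat L)_x\|_2^2\le\beta/(2\xi)+o(1)$. By
\eqref{eq:GR} and Theorem~\ref{thm:local},
\[
 \|\widehat L_x\|_p^p\le Cn/g+n^{-2}=o(1/n).
\]
Also $\|K_x\|_p^p\le C\kappa^{p-2}=o(1/n)$.

Between points satisfying \eqref{eq:rows}, the entries of $L-\widehat L$
are $O(n^{-1/7})$, and so are the $L^2$ norms of its rows. The other
points are negligible, because $|L|\le Cn$ everywhere. This proves
\eqref{eq:hyp}. Finally, $\max_{i\ne j}|\widehat L(x_i,x_j)|=o_P(1)$ by
\eqref{eq:points}, \eqref{eq:GR} and $d_*\to\infty$.
\end{proof}

\subsection{Proofs of the main theorems}

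Take $\eta=\sqrt\varepsilon$. The limits below are continuous in the
parameters. By monotonicity, it does not matter whether the window
contains its endpoint $1/4-\varepsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:count}(i) and of the limit of $N_0/n$]
Let $0<\beta<\infty$. By Lemma~\ref{lem:verify}, the matrices $\mathbf M$
and $\mathbf K$ have the same limiting spectral distributions. These have
mean zero and bounded second moment. Apply Lemma~\ref{lem:sample} to
$n-1$ points, with $y=y'$ the remaining point. For large $u$, the Schur
complement formula shows that a diagonal entry of $(w-\mathbf K)^{-1}$
tends to $1/u$ in probability, where
\[
 w=u+1-\sqrt{1-\beta/u}.
\]
These entries are bounded with high probability, by the lemma for a
smaller $u$. Hence the spectral distribution converges in probability to
a law $\nu_\beta$ with Stieltjes transform
$\int(w-x)^{-1}d\nu_\beta=1/u(w)$. On the upper half-plane,
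\begin{equation}\label{eq:cubic}
 u(u-w)(u-w+2)+\beta=0 .
\end{equation}
Thus $u$ extends continuously to the real axis and has no zeros, and
$\nu_\beta$ has a density bounded by $1/(\pi|u|)$. With $\xi=u+1-w$,
\[
 \int\log(w-x)\,d\nu_\beta(x)=\log u+\frac1\beta\Bigl(\frac{\xi^3}3-\xi+\frac23\Bigr).
\]
Indeed, both sides have derivative $1/u$ and equal $\log w+o(1)$ at
infinity. Take imaginary parts at $w=2+i0$, where $u^3-2u^2+\beta=0$.
This gives
\[
 \nu_\beta((2,\infty))=\frac1\pi\Bigl(\arg u-\frac{\Im u^3}{6\beta}\Bigr).
\]
The root $u$ cannot be negative, since $\nu_\beta$ has mean zero. If
$\beta\le32/27$, all roots are real and the mass is zero. Otherwise the
only real root is negative, so $u=|u|e^{i\alpha}$ is not real. Vieta's
formulas give $|u|^3=2\beta\cos\alpha$ and
$|u|=4\cos\alpha/(4\cos^2\alpha-1)$. Hence the mass is $F(\beta)$, as
defined in \eqref{eq:F}. Proposition~\ref{prop:reduction} now proves (i)
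for $0<\beta<\infty$.

For large $\beta$ and $-\beta^{1/6}\le w\le2$, equation \eqref{eq:cubic}
forces $|u|\ge c\beta^{1/3}$. So
$\nu_\beta([-\beta^{1/6},2])\le C\beta^{-1/6}$. By \eqref{eq:endpoint},
\[
 F(\beta)-o_P(1)\le N_0/n\le F(\beta)+C\beta^{-1/6}+Z/n+o_P(1).
\]
Letting $\beta\to\infty$ proves $N_0/n\to1/3$. The cases $\beta=0$ and
$\beta=\infty$ of (i) follow by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(ii)]
Here $n^2=O(g\eta^2)$. We first locate the large entries of $\mathbf M$.
Put $\rho_1=2\log(1/\eta)+0.01\log g\le0.68\log g$. Two discs of radius
$\rho_1$ with centres at distance $d$ overlap in area at most
$Ce^{\rho_1-d/2}$. By (R3) and (R4), the part of $B(x,\rho_1)$ on which
the projection to $Y$ is not injective has average area at most
\[
 \LL e^{\rho_1}\bigl(\av\ee+e^{\rho_1-R}\bigr)=o(\eta^{-2}).
\]
So with high probability no pair $x_i,x_j$ is joined by two geodesics of
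length at most $\rho_1$. By \eqref{eq:G0}, \eqref{eq:points} and (R3),
uniformly in $i\ne j$,
\begin{equation}\label{eq:entries}
 \mathbf M_{ij}=(1+o_P(1))\,\xi_{ij}+o_P(1),\qquad
 \xi_{ij}=\frac2{\pi\eta}\,e^{-d_Y(x_i,x_j)/2}.
\end{equation}

Fix $\xi>0$. The event $\xi_{ij}>\xi$ says that $x_j$ lies in a ball
about $x_i$. The area of this ball is at most $4/(\pi\xi^2\eta^2)$, and
its average area is asymptotic to that value. The expected number of such
pairs is therefore $(1+o(1))n^2/(2\pi^2\xi^2g\eta^2)$. The expected
number of two such pairs with a common index is $O(1/n)$. By the
Chen--Stein method, the number of pairs is asymptotically Poisson.

Similarly, by \eqref{eq:GR}, the expected number of triples containing
two pairs with $|G^R|>c\kappa\eta$ is at most
\[
 \LL n\Bigl(\frac n{g\kappa^2\eta^2}\Bigr)^2\le\LL g^{-1/6}\kappa^{-4}=o(1).
\]
So with high probability each row of $\mathbf M-\mathbf K$ has at most
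one nonzero entry.

Fix a small $\delta>0$. Let $S$ consist of the indices of the pairs with
$\xi_{ij}>\delta$. Its size is tight. By \eqref{eq:entries},
$\mathbf M=\mathbf K+\mathbf K_S$ up to an error of norm at most
$2\delta$, where $\mathbf K_S$ has the entries $\mathbf M_{ij}$ on these
disjoint pairs.

At the root $u$ of the theorem, $\sqrt{1-\beta/u}=u-1$. Thus $u+m=2$, and
the condition of Lemma~\ref{lem:verify} is equivalent to $u>4/3$. For
$\tilde u$ near $u$, the condition still holds, and $\tilde u+m(\tilde u)$
is strictly increasing.

Condition on $k$ specified disjoint pairs having $\xi_{ij}>\delta$. The
other points stay independent and uniform, and the $2k$ points have
marginals at most $C\mu/n$. So Lemma~\ref{lem:sample} applies at
$\tilde u$, with failure probability $o(1)$. The probabilities of the
conditioning events have a bounded sum over all choices of $k$ pairs.
Hence the conclusion of the lemma holds with high probability for the
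random set $S$.

For $w=\tilde u+m(\tilde u)+o(1)$, the matrix $w-\mathbf K$ is then
positive on the complement of $S$. By Lemma~\ref{lem:verify}, the Schur
complement of $w-\mathbf K-\mathbf K_S$ on $S$ is
$\tilde u-\mathbf K_S+o_P(1)$. The number of eigenvalues of
$\mathbf K+\mathbf K_S$ above $w$ is therefore, with high probability,
the number of pairs with $\xi_{ij}>\tilde u$. Apply
Proposition~\ref{prop:reduction}, and let $\delta\to0$ and
$\tilde u\to u$ from both sides. With high probability, $N_\varepsilon$
equals the number of pairs with $\xi_{ij}>u$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For (a) and (b), take $\varepsilon=x(n/g)^{2/3}$. Then
$\beta=\pi^{-2}x^{-3/2}$, which is below $32/27$ exactly when $x>x_*$,
and $n^2/(g\varepsilon)=(n/g^{1/4})^{4/3}/x$. Use
Theorem~\ref{thm:count}(ii) for $x>x_*$, and Theorem~\ref{thm:count}(i)
for $x<x_*$. For (c), take $\varepsilon=xn^2/g$. Then $\beta=0$ and
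$u=2$.

By passing to subsequences, it remains to prove tightness for bounded
$n$. Take any $\eta\to0$ with $g\eta^3\to\infty$. Then
$\E\mathbf M_{ij}^2\le C/(g\eta^3)\to0$. By
Proposition~\ref{prop:reduction}, $\Def(X)\le\eta^2$ with high
probability. Since $g\eta^3$ may grow arbitrarily slowly,
$g^{2/3}\Def(X)$ is tight.
\end{proof}

\end{document}
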